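# Quantum invariants of 3-manifolds: Borel summation of the perturbative expansion for all simple Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the perturbative series of Ohtsuki and Le is resurgent and Borel summable, for every simple Lie algebra and every rational homology 3-sphere. The singularities of its Borel transform lie in finitely many arithmetic progressions, which consist of values of the dilogarithmic regulator on the Bloch group of $\bar{\mathbb Q}$. For every closed 3-manifold we also continue the generating series of its quantum invariants to the complement of a finite set.

## 0. Introduction

**0.1.** Let $\mathfrak g$ be a simple complex Lie algebra and $M$ a closed connected oriented 3-manifold. The quantum invariants $\tau^{\mathfrak g}_M$ and $\tau^{P\mathfrak g}_M$ of [Le] are functions on roots of unity. For a rational homology sphere $M$, Ohtsuki [O] (for $sl_2$) and Le [Le] (for all $\mathfrak g$) used congruences between their values to define a formal series
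$$\mathfrak t^{P\mathfrak g}_M(\hbar)=\sum_{n\ge0}c_n\hbar^n,\qquad q=e^\hbar .$$
It diverges in general. We will show that it nevertheless has canonical analytic sums. These are obtained from the Borel transform
$$\mathcal B_M(p)=\sum_{n\ge1}c_n\frac{p^{n-1}}{(n-1)!}.$$

**0.2.** Call $\omega\in\mathbb C$ a *regulator value* if there are algebraic numbers $z_i\ne0,1$ and a number $w\in\mathbb C$ such that, for some choice of branches,
$$\sum\log z_i\wedge\log(1-z_i)=2\pi i\wedge w\quad\text{in }\textstyle\bigwedge^2_{\mathbb Q}\mathbb C,$$
$$\omega\equiv\sum\Big(\mathrm{Li}_2(z_i)+\tfrac12\log z_i\log(1-z_i)\Big)-\pi i w \pmod{\pi^2\mathbb Q}.$$
Thus $\omega$ is the regulator of the element $\sum[z_i]$ of the rational Bloch group. Complex Chern–Simons invariants of flat $SL_2(\mathbb C)$-connections are numbers of this kind [N].

**Theorem 0.1.** *Let $M$ be a rational homology 3-sphere and $\mathfrak g$ any simple Lie algebra. There is a set $\Omega$ of regulator values, a finite union of cosets of $4\pi^2\mathbb Z$, with the following properties.*

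*a) $\mathcal B_M$ converges near $0$ and continues analytically along every path in $\mathbb C\setminus\Omega$.*

*b) In a closed sector containing no real direction, every branch of $\mathcal B_M$ is $O(e^{C|p|})$ at infinity, for some $C$.*

*Hence, for every non-real direction $\theta$ whose open ray misses $\Omega$, the Borel sum*
$$c_0+\int_0^{\infty e^{i\theta}}e^{-p/\hbar}\mathcal B_M(p)\,dp$$
*converges in a disk $\operatorname{Re}(e^{i\theta}/\hbar)>C$.*

Lateral sums exist in the remaining non-real directions. All these sums are invariants of $M$ which depend holomorphically on $\hbar$ and have $\mathfrak t^{P\mathfrak g}_M$ as asymptotic expansion.

**0.3.** Fix an integer $a\ge1$, and let $\tau$ be $\tau^{\mathfrak g}_M$ or $\tau^{P\mathfrak g}_M$. Let $\tau_r$ be its value at $q^x=e^{2\pi iax/r}$ when this is defined at shifted level $r$ in [Le]. Put $\tau_r=0$ otherwise.

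**Theorem 0.2.** *For every closed $M$ and every $\mathfrak g$, the series $\sum_r\tau_rz^r$ converges near $0$ and continues analytically along every path in $\mathbb C^*\setminus E$. Here $E$ is a finite set of numbers $e^{\omega/2\pi i}$, with $\omega$ a regulator value.*

**0.4.** Analytic continuation of both series was conjectured by Garoufalidis [G1, G2]; see [GMP] for its role in physics. Garoufalidis and Le [GL2] proved that $\mathcal B_M$ converges near $0$ for integral homology spheres. For Seifert and plumbed manifolds there are explicit integral formulas, which have been studied in [LR, Ma, CG, AM, GP, Mu]. Fantini and Wheeler [FW] proved summability of a related series for the knots $4_1$ and $5_2$. Analytic functions asymptotic to the Ohtsuki series are constructed in examples in [KMM]. We know of no published proof of Theorem 0.1 for a closed hyperbolic manifold.

Garoufalidis also predicted that the singularities come from flat connections on $M$ itself. We do not prove this, and Gukov and Putrov [GP] argue that connections "at infinity" must be allowed. We do not treat the real directions or the local nature of the singularities.

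**0.5.** We write the invariants as $q$-hypergeometric sums, extending [GL1] to all $\mathfrak g$. A $q$-factorial is an infinite product of Gamma functions. This goes back to Barnes; see [GK] for its role in resurgence. We replace the first $N$ factors by Euler integrals and keep the others as an amplitude. Cycles are then moved by flows, as is usual for exponential integrals [P, Br, KS]. The new ingredients are two estimates that are uniform in $N$: a lower bound for the gradient, and an upper bound for the expansion of volume.

**0.6.** Section 1 treats hypergeometric sums. Section 2 reduces both theorems to a statement about sums at roots of unity, which is proved in the remaining sections. Section 3 gives the integral formula and Section 4 the gradient bound. Sections 5 and 6 deal with continuation and growth.

## 1. Quantum invariants as hypergeometric sums

### 1.1. General

A *term* is a function on $\mathbb Z^d$ which vanishes outside a rational polyhedron $\Pi$, and on $\Pi$ equals
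$$(-1)^{\ell_0(k)}q^{Q(k)}\prod_j(q^{d_j};q^{d_j})_{\ell_j(k)}^{\pm1}.$$
Here $Q$ is a rational polynomial of degree $\le2$, the $d_j$ are positive integers, and the $\ell_j$ are integral affine forms, non-negative on $\Pi$ for $j\geq1$.

A function of $n\in\mathbb Z^p$ is *hypergeometric* if it is a finite linear combination of sums $\sum_kt(n,k)$, where $t$ is a term with $|k|\le C(1+|n|)$ on its support. This class is closed under products, affine substitutions and sums over linearly bounded polyhedral ranges. It contains the $q$-binomial coefficients, with upper entry of either sign.

### 1.2. Link invariants

We use the notation of [Le]. Thus $X$ and $Y$ are the weight and root lattices, and $\Lambda_\mu$ is the simple module of highest weight $\mu$. The invariant $Q_L(\mu_1,\dots,\mu_m)$ is the product of $J_L(\Lambda_{\mu_1-\rho},\dots,\Lambda_{\mu_m-\rho})$ and the quantum dimensions of the colors.

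**Proposition 1.1.** *For every framed link $L$, the function $Q_L$ is hypergeometric on $(\rho+X_+)^m$.*

*Proof.* A *word* is a product $K_\beta X_1^{(a_1)}\cdots X_p^{(a_p)}$, with fixed letters $X_j\in\{E_i,F_i\}$ and variable exponents $(\beta,a)$. Call a family $u(n)$ in the quantum group hypergeometric if it is a combination of words of finitely many types, with hypergeometric coefficients and exponents $O(1+|n|)$.

Such families are closed under products. They are preserved by the braid group operators, because $T_i(E_j^{(n)})$ and $T_i(F_j^{(n)})$ are given by formulas of this kind [Lu, 37.1.3]. So the divided PBW monomials $E^{(n)}$ and $F^{(n)}$ are hypergeometric.

Under the Drinfeld pairing, $(F^{(n)},E^{(n')})=\delta_{nn'}/c(n)$, where $c$ is a term. Up to its Cartan factor, the $R$-matrix is $\sum c(n)F^{(n)}\otimes E^{(n)}$ [J, 8.29–8.30]. This is a product of $q$-exponentials, so its inverse has the same form with the order of the roots reversed.

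Present $L$ as a closed braid, expand each $R^{\pm1}$, and fix the weight on each strand. Then $J_L$ becomes a linearly bounded sum of terms multiplied by traces, one for each component. Each trace is that of a hypergeometric family $u$ of weight zero on a weight space of some $\Lambda_\mu$. In the Grothendieck group, $\Lambda_\mu$ is the alternating sum of the Verma modules $M(w(\mu+\rho)-\rho)$. It therefore suffices to treat traces on weight spaces of $M(\lambda)$.

On a vector of weight $\nu$ we have [Lu, 23.1.3]
$$E_i^{(a)}F_i^{(b)}=\sum_t\begin{bmatrix}a-b+\langle\nu,\alpha_i\rangle\\ t\end{bmatrix}_iF_i^{(b-t)}E_i^{(a-t)}.$$
Applying this a bounded number of times gives $uF^{(k)}1_\lambda=y(k)1_\lambda$, where $y(k)$ is a hypergeometric combination of words in the $F_i$ alone. In the same way, using a lowest weight module, $E^{(k)}$ is such a combination of words in the $E_i$.

The trace is $\sum_kc(k)\,(y(k),E^{(k)})$, taken over the $k$ of the given weight. By the coproduct formula for divided powers, the pairing of two words is a sum of terms. It is indexed by the non-negative integer matrices whose row and column sums are the exponents of the two words. So the trace is hypergeometric. ∎

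### 1.3. The perturbative series

The next argument adapts the use of $q$-binomial bases in [H, BL].

**Proposition 1.2.** *One has $\mathfrak t^{P\mathfrak g}_M=f(\hbar)\sum_{n\ge0}a_n$, where $f$ is a convergent series and $a_n$ is hypergeometric in $n$, with $\operatorname{ord}_\hbar a_n\ge n/6-C$.*

*Proof.* By [Le, §5.3], $\mathfrak t^{P\mathfrak g}_M$ is a convergent series times $\langle Q_L\rangle$. Here $L$ is a link with zero linking matrix. The Gaussian average $\langle\ \rangle$ is defined on polynomials in the colors by
$$\big\langle q^{\sum(\beta_i|\mu_i)}\big\rangle=q^{-\sum|\beta_i|^2/2b_i},\tag{1.1}$$
for certain non-zero integers $b_i$. A polynomial of degree $j$ has average of order $\ge-j/2$.

Write $Q_L=H(k)$, where $k\in\mathbb Z_+^p$ lists the coordinates of the $\mu_i-\rho$. We claim that
$$\text{the coefficient of $\hbar^s$ in $H$ is a polynomial of degree}\le\tfrac32(s+C).\tag{1.2}$$
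Indeed, $J_L$ is obtained from the Kontsevich integral [LM], which is the exponential of a series of connected diagrams [BGRT]. There are no struts, since the linking matrix is zero. Any other connected diagram of degree $s$ has at most $3s/2$ legs. Finally, an element of $U(\mathfrak g)$ of degree $j$ has trace on $\Lambda_\mu$ equal to $\dim\Lambda_\mu$ times a polynomial of degree $\le j$. This proves (1.2).

Let $\binom kj_q=\prod_l(q^{k_l-j_l+1};q)_{j_l}/(q;q)_{j_l}$. Its constant term is $\binom kj$, and its coefficient of $\hbar^s$ has degree $\le|j|+s$. Subtracting such expressions from $H$, order by order in $\hbar$, preserves (1.2). We obtain
$$H(k)=\sum_jh_j\binom kj_q,\qquad\operatorname{ord}h_j\ge\tfrac23|j|-C .$$
By $q$-binomial inversion, $h_j$ is hypergeometric. By the $q$-binomial theorem and (1.1), so is $\langle\binom kj_q\rangle$, and its order is $\ge-|j|/2$. The average is $\hbar$-adically continuous on series satisfying (1.2). So we may take $a_n=\sum_{|j|=n}h_j\langle\binom kj_q\rangle$. ∎

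## 2. Sums at roots of unity

### 2.1. Admissible sequences

For real $|\sigma|<\frac12+\frac1{2r}$ put
$$D_r(\sigma)=2^{r\sigma}\prod_{\lambda=\frac12,\frac32,\dots}(r\lambda)^{-2r\sigma}\,\frac{\Gamma(r(\lambda+\sigma)+\frac12)}{\Gamma(r(\lambda-\sigma)+\frac12)}.\tag{2.1}$$
The product converges by Stirling's formula. From the product formula for the cosine,
$$D_r(-\sigma)=D_r(\sigma)^{-1},\qquad \frac{D_r(\sigma+\frac1{2r})}{D_r(\sigma-\frac1{2r})}=2\cos\pi\sigma.\tag{2.2}$$

A sequence is *admissible* if, for large $r$, it is a linear combination of finitely many sums
$$F_r=\sum_ke^{2\pi iQ(k,r)/r}\prod_{i=1}^nD_r\big(\ell_i(k,r)/r\big).\tag{2.3}$$
Here $Q$ and $\ell_i$ are rational polynomials of degrees $\le2$ and $\le1$. The pair $(k,r)$ runs over the integer points of a rational polyhedron on which $|k|\le Cr$ and $|\ell_i|<(r+1)/2$.

Admissible sequences form an algebra. It contains the periodic sequences. It also contains $r^{\pm1}$, since $D_r(\frac{r-1}{2r})^2=\prod_{j=1}^{r-1}2\sin\frac{\pi j}r=r$.

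**Theorem 2.1.** *Let $F_r$ be admissible. Then $G(u)=\sum F_re^{ru}$ converges in a left half-plane. There is a finite union $\Sigma\ni0$ of cosets of $2\pi i\mathbb Z$ such that $2\pi i\Sigma$ consists of regulator values and the following hold.*

*a) $G$ continues along every path in $\mathbb C\setminus\Sigma$.*

*b) Continue $G$ to a point $u_1$ close to $0$, and let $\varphi$ be the difference of its two continuations to $-u_1$ along half-circles about $0$. Then every branch of $\varphi$ has at most exponential growth in every closed sector containing no vertical direction.*

### 2.2. Specialization

**Lemma 2.2.** *Let $H(r;q)$ be hypergeometric in $r$, and let $\xi=e^{2\pi ia/r}$. The constant term of $H(r;\xi e^\epsilon)$ at $\epsilon=0$ is admissible.*

*Proof.* Consider a factor $(q^d;q^d)_\ell$. Since $\ell=O(r)$, we can cut the sum into finitely many pieces on which $r\bmod ad$ and $\lfloor ad\ell/r\rfloor$ are constant.

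On each piece, $1-\xi^{dj}$ vanishes only for $j=cr/ad$, with $c$ in a fixed finite set. These $j$ contribute a fixed Laurent series in $r\epsilon$. The other $j$ form finitely many intervals with affine endpoints. They contribute $\prod(1-\xi^{dj})$ times a power series in $\epsilon$, whose coefficients are polynomials in sums $\sum_jj^b(1-\xi^{dj})^{-b'}$.

The order of the pole is bounded. So the constant term is a finite combination of polyhedral sums, with additional variables $j$. Each summand is a product of a sign, a power $\xi^{Q}$, a power of $r$, a monomial in the variables, and factors $\prod(1-\xi^{dj})^{\pm1}$ over intervals as above. A monomial is, up to sign, the number of points in a box, so it can be replaced by further summation.

Finally, $1-\xi^{dj}=\prod_{c=0}^{ad-1}(1-e^{2\pi i(j/r+c/ad)})$. On one interval each of these factors equals $e^{\pi i\sigma}\,2\cos\pi\sigma$, where $\sigma-j/r$ is constant and $|\sigma|<\frac12$. Now use (2.2). ∎

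### 2.3. Proof of Theorem 0.2

By [Le], $\tau=F_L/(F_+^{\sigma_+}F_-^{\sigma_-})$, where $F_L$ is the sum of $Q_L$ over lattice points of the alcove. It is admissible by Proposition 1.1 and Lemma 2.2. Moreover $F_-=\overline{F_+}$ and
$$F_+=\gamma\Big/\prod_{\alpha>0}(1-\xi^{(\alpha|\rho)}),$$
where $\gamma$ is a quadratic Gauss sum over $X/rY$ or $Y/rY$.

The number $|\gamma|^2$ is the order of this group times the sum of a character over the radical of the bilinear form. Elements of the radical have the form $ry$, with $y$ in the fixed finite group $\frac1aY^*/Y$. Both membership in the radical and the value of the character are periodic in $r$. Thus $|\gamma|^2$ is a power of $r$ times a periodic function.

It follows that $\gamma^{-1}=\bar\gamma/|\gamma|^2$, extended by zero, is admissible. So is $\tau_r$, and Theorem 2.1 a) applies. ∎

### 2.4. Proof of Theorem 0.1

Adding a convergent series, or multiplying by one, preserves the assertions. Indeed, its Borel transform is entire of exponential type. So by Proposition 1.2 we may consider $\sum_{n\ge n_0}a_n$ with $n_0$ large.

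Choose $C_1$ so that all factors $1-q^j$ occurring in $a_n$ have $j\le C_1n$. For $|x|\le1$ we have $|x|/4\le|e^x-1|\le2$. It follows that $a_n$ is holomorphic in $|\hbar|\le1/(C_1n)$ and bounded by $C^n$ on the boundary circle.

Write $a_n|_{\hbar=2\pi i/r}=\sum_ja_{nj}r^{-j}$ and $b_n(p)=\sum_ja_{nj}p^{j-1}/(j-1)!$. Cauchy's estimate gives
$$|b_n(p)|\le e^{Cn(1+|p|)}.$$
Since $b_n$ vanishes to order $\ge n/7$, the Schwarz lemma gives $|b_n|\le2^{-n}$ on a fixed disk $|p|\le2\delta$. So $b=\sum b_n$ converges there. For the series under consideration, $b(u)=2\pi i\,\mathcal B(2\pi iu)$.

For a large integer $K$, the sequence $F_r=\sum_{n_0\le n\le r/K}a_n|_{\hbar=2\pi i/r}$ is admissible by Lemma 2.2. We have
$$F_r-\int_0^\delta e^{-rp}b\,dp=\sum_{n\le r/K}\int_\delta^\infty e^{-rp}b_n\,dp-\sum_{n>r/K}\int_0^\delta e^{-rp}b_n\,dp .$$
By the two bounds on $b_n$, the right side is exponentially small if $K$ is large. Hence
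$$G(u)=\int_0^\delta\frac{b(p)\,dp}{1-e^{u-p}}+\text{a function holomorphic near }\{\operatorname{Re}u\le0\}.$$
Taking $u_1<0$ in Theorem 2.1 b), we get $\varphi=\pm2\pi ib$. The theorem follows, with $\Omega=2\pi i\Sigma$. ∎

## 3. An integral formula

### 3.1. General

It is enough to prove Theorem 2.1 for one sum (2.3), with $n\geq1$. We split $(k,r)$ into congruence classes and translate $k$ by multiples of $r$. We may then assume:

- $r$ runs over one class modulo an integer $m$;
- each $\ell_i(k,r)+r/2$ is constant modulo $\mathbb Z$, for all $k\in\mathbb Z^d$;
- the polyhedron is cut out of a box $0\le k_j\le Kr$, with $K$ an integer, by inequalities $h(k,r)\ge0$ with $h$ integral affine.

With $x=k/r$ write
$$\ell_i/r=L_i(x)+c_i/r,\qquad Q/r=rQ_2(x)+Q_1(x)+Q_0/r.$$
Let $N$ be a large integer and $B_N=\{x\in\mathbb C^d:|x|<c_0N\}$, where $c_0>0$ is chosen so that $|L_i|<N/4$ on $B_N$. **Constants $C$ never depend on $N$.** We take $r\ge r_0$, where $r_0$ may depend on $N$. This changes $G$ only by an entire function.

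### 3.2. The factors with $\lambda>N$

Put $\eta_\lambda(w)=w\log(w/\lambda)-w+\lambda$. Binet's formula reads
$$\mu(w):=\log\frac{\Gamma(w+\frac12)}{\sqrt{2\pi}\,w^we^{-w}}=\int_0^\infty e^{-ws}\beta(s)\,ds,\qquad\beta(s)=\frac1{2s\sinh(s/2)}-\frac1{s^2}.$$
In (2.1), the product of $2^{r\sigma}$ and the factors with $\lambda>N$ is $\exp(rg_N(\sigma)+\mu_N(\sigma))$, where
$$g_N(\sigma)=\sigma\log2+\sum_{\lambda>N}\big(\eta_\lambda(\lambda+\sigma)-\eta_\lambda(\lambda-\sigma)\big),$$
$$\mu_N(\sigma)=\sum_{\lambda>N}\big(\mu(r\lambda+r\sigma)-\mu(r\lambda-r\sigma)\big).$$
Note that $g_N'=\log2+\sum_{\lambda>N}\log(1-\sigma^2/\lambda^2)$. Put $V_N=2\pi iQ_2+\sum_ig_N(L_i)$, and define the amplitude $A_N$ by
$$e^{2\pi iQ/r}\prod_i\exp\big((rg_N+\mu_N)(L_i+c_i/r)\big)=e^{rV_N(x)}A_N(x,r).$$

**Lemma 3.1.** *One has $A_N(x,r)=r\int_0^\infty e^{-rp}\hat A_N(x,p)\,dp$. Here $\hat A_N$ is holomorphic for $x\in B_N$ and $p\in\{|p|<N\}\cup\{|\arg p|<\pi/6\}$, and $|\hat A_N|\le e^{C(N+|p|)}$.*

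*Proof.* We show that $\log A_N=a_0(x)+\int_0^\infty e^{-rp}a_1(x,p)\,dp$, with $|a_0|\le CN$ and $|a_1|\le Ce^{C|p|}$. This is clear for the contribution of $Q$.

For $g_N$, use Taylor's formula and the bound $|g_N^{(j)}(L_i)|\le Cj!\,N^2(4/N)^j$. For $\mu_N$, put $w_\pm=\lambda\pm L_i$. The contribution to $a_1$ is
$$\sum_{\lambda>N}\ \sum_\pm\pm\,e^{\mp c_ip/w_\pm}\,\beta(p/w_\pm)/w_\pm .$$
The inner sum is $O\big((N+|p|)\lambda^{-2}e^{C|p|/N}\big)$, which suffices.

Now take $\hat A_N=e^{a_0}\big(1+\sum_{j\ge1}1*a_1^{*j}/j!\big)$, where $*$ is convolution in $p$. ∎

### 3.3. The factors with $\lambda<N$

Let $H^+$ be the boundary of the half-strip $\operatorname{Re}t\ge0$, $0\le\operatorname{Im}t\le2\pi$, and let $H^-=H^+-\pi i$. Orient both so that the vertical side goes up. Put
$$I^+(s)=\int_{H^+}f\,e^{st-r\lambda e^t}dt,\qquad I^-(s)=\frac1{2\pi i}\int_{H^-}e^{(1-s)t+r\lambda e^t}dt.$$
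Here $f=t/2\pi i$ for $s\in\mathbb Z$, and $f=(e^{2\pi is}-1)^{-1}$ otherwise. In our applications $s$ lies in a fixed class modulo $\mathbb Z$, so $f$ is fixed.

By the formulas of Euler and Hankel, for $s>0$ and any $s'$,
$$r\lambda\,I^+(s)I^-(s')=(r\lambda)^{s'-s}\,\Gamma(s)/\Gamma(s').\tag{3.1}$$
This expresses the remaining factors of (2.1). For $s>0$ one may replace $H^+$ by $\mathbb R$ and $f$ by $1$. We do so whenever $\lambda$ exceeds a large constant $\lambda_0$.

With $\lambda=1$, the product $rI^+(h+1)I^-(h+1)$ equals $1$ for integers $h\ge0$ and $0$ for integers $h<0$. Inserting these products, we extend the sum to the whole box.

### 3.4. The sum over the box

Consider one coordinate $k$, and insert the identity (again with $\lambda=1$)
$$1=r^2I^+(k+1)I^+(Kr-k+1)\cdot\frac{r^{Kr}}{k!\,(Kr-k)!}.$$
If $\phi$ is holomorphic near the disk $|x-K/2|\le K$, then
$$\sum_{k=0}^{Kr}\frac{r^{Kr}\phi(k/r)}{k!(Kr-k)!}=\frac r{(2\pi i)^2}\int_Z\phi(x)\,e^{r(e^{t'}+e^{t''}-xt'-(K-x)t'')}\,dx\,dt'dt''.\tag{3.2}$$
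Here $(t',t'')$ is taken modulo $(2\pi i,2\pi i)$. With $y=t'-t''$, the chain $Z$ is given by
$$x=K/2+Ke^{i\vartheta},\qquad y\in e^{-i\vartheta}\mathbb R_+,\qquad|e^{t''}|=(1+|e^y|)^{-1}.$$

To check (3.2), integrate over $t''$ first. This gives $r^{Kr}(1+e^y)^{Kr}/(Kr)!$. Then use $r\int e^{(k-rx)y}dy=(x-k/r)^{-1}$ and Cauchy's formula.

We make $Z$ a cycle by filling in the $x$-disk at $y=0$, where the form vanishes. On $Z$ the real part of the exponent is at most $r(C-K|y|/2)$.

### 3.5. The result

Let $\mathcal X_N$ be the space of $x\in B_N$ and of all the variables $t_\nu$ introduced above, with the identifications made in (3.2). Put
$$S=V_N(x)+\sum_\nu\epsilon_\nu\big(w_\nu(x)t_\nu-\lambda_\nu e^{t_\nu}+\lambda_\nu\big).\tag{3.3}$$
This is defined modulo $2\pi i$. The indices $\nu$ come in pairs, with $\epsilon_\nu=+1$ and $-1$:

- for each $i$ and each $\lambda<N$, a pair with $\lambda_\nu=\lambda$ and $w_\nu=\lambda\pm L_i(x)$;
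- a fixed number of *auxiliary* pairs, with $\lambda_\nu=1$ and the same integral affine form $w_\nu$ for both members.

**Proposition 3.2.** *We have*
$$F_r=r^{\alpha_N}\int_{\Gamma_N}e^{rS}A_N(x,r)\,\varpi_N,\qquad\varpi_N=dx\wedge\bigwedge_\nu\lambda_\nu^{1/2}f_\nu\,e^{\gamma_\nu t_\nu}dt_\nu .$$
*Here $\alpha_N-nN$ is a fixed non-negative integer and the $\gamma_\nu$ are bounded real numbers. The $f_\nu$ are bounded constants, except for boundedly many equal to $t_\nu/2\pi i$. On the cycle $\Gamma_N$ we have $|x|\le C$ and $\operatorname{Re}S\le C\log N$, and $\operatorname{Re}S\to-\infty$ at infinity. The integral converges absolutely.*

*Proof.* Let $\Gamma_N$ be the product of the contours above. At each end, $\operatorname{Re}S$ decreases at least linearly, so the integral converges for $r\ge r_0$. It remains to bound $\operatorname{Re}S$.

The function $V_N$ is bounded for $|x|\le C$. The auxiliary pairs and the pairs with $\lambda\le\lambda_0$ contribute at most $C$. For $\lambda>\lambda_0$ we have $w=\lambda+O(1)$, and the contribution of one variable is bounded as follows.

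- On $\mathbb R$ it is at most $\eta_\lambda(\operatorname{Re}w)\le C/\lambda$.
- At $t=i\vartheta\in H^-$ it is $\vartheta\operatorname{Im}w-\lambda(1-\cos\vartheta)\le C/\lambda$.
- On the horizontal sides of $H^-$ it is negative.

Summing over $\lambda<N$ gives the bound. ∎

## 4. Critical values

In this section and the next, $\mathcal X_N$ carries the Euclidean metric.

**Proposition 4.1.** *There is a finite union $\Sigma\ni0$ of cosets of $\mathbb L=\frac{2\pi i}m\mathbb Z$ such that $2\pi i\Sigma$ consists of regulator values and the following holds. For each $\delta>0$ there is $\varepsilon(\delta)>0$, independent of $N$, with*
$$\operatorname{dist}(-S,\Sigma)\ge\delta\ \Longrightarrow\ \|\nabla S\|\ge\varepsilon(\delta).$$

The link between ordinary critical points and the Bloch group is due to Nahm and Kontsevich; see [G2]. We must also control critical points at infinity.

Take a sequence of points, with varying $N$, along which $\|\nabla S\|\to0$. We pass to subsequences freely. By a *lattice number* we mean a rational number whose denominator divides an integer depending only on the sum (2.3). It suffices to show that, modulo $2\pi i$ times lattice numbers, $S$ converges to one of finitely many numbers $S_*$, and that each $-2\pi iS_*$ is a regulator value.

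### 4.1. Elimination of the variables $t_\nu$

The numbers $\delta_\nu=\lambda_\nu e^{t_\nu}-w_\nu$ satisfy $\sum|\delta_\nu|^2\to0$. Consider the indices for which $w_\nu$ stays away from $0$. For them $t_\nu=\log(w_\nu/\lambda_\nu)+O(\delta_\nu/w_\nu)$, with some branch of the logarithm, and $\sum|w_\nu|^{-2}$ is bounded. By the Cauchy–Schwarz inequality, replacing all these $t_\nu$ by the logarithms changes $S$ and $\partial_xS$ by $o(1)$.

Fix $i$, put $\sigma=L_i(x)$, and consider the part of $S$ belonging to $i$. If all its variables are replaced, it becomes a branch of
$$\Lambda(\sigma)=\Psi(\sigma+\tfrac12)-\frac{\pi i}2\sigma^2+\frac{\pi i}{24},\qquad\Psi(s)=-\frac{\mathrm{Li}_2(e^{2\pi is})}{2\pi i}.$$
Indeed, both functions have derivative $\log(2\cos\pi\sigma)$ and vanish at $0$. Different branches differ by $2\pi i(b\sigma+b')$, with $b,b'$ lattice numbers. There are three cases.

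1. $\operatorname{Im}\sigma\to\pm\infty$. The part is $\mp\pi i\sigma^2/2+2\pi i(b\sigma+b')$, up to $o(1)$ in value and derivative.

2. For suitable integers $p$, the number $s=\sigma+\frac12-p$ tends to a non-zero limit with real part in $[0,1)$. The part is $\Psi(s)-\pi i\sigma^2/2+2\pi i(b\sigma+b')$. For $\Psi$ we use the local branch given at the limit by the principal $\mathrm{Li}_2$, taken from above on the cut.

3. For suitable integers $p$, $s\to0$. Then exactly one $w_\nu=\pm s$ tends to $0$, and we do not replace $t_\nu$. We have $\lambda_\nu e^{t_\nu}\to0$. The rest is $\Lambda-\epsilon_\nu\eta_{\lambda_\nu}(w_\nu)$, which is holomorphic near $s=0$ with bounded second derivative. Since $\Psi(0)=\pi i/12$, the part has value $Ts+2\pi ib'+o(1)$, where $T$ is its $\sigma$-derivative.

An auxiliary pair gives $2\pi ibw$ if $w$ stays away from $0$. If $w\to0$ it behaves as in case 3, with $s=w$.

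Let $I$ index the occurrences of case 2 and $J$ those of case 3. Up to $o(1)$ in value and $x$-gradient,
$$S=2\pi iP(x)+\sum_{i\in I}\Psi(s_i)+\sum_{j\in J}T_js_j .$$
Here $P$ is quadratic and the $s_j$ are affine in $x$. Their coefficients are lattice numbers, and their top-degree parts take finitely many values.

### 4.2. Linear algebra

Put $y_i=\Psi'(s_i)/2\pi i$ for $i\in I$, $y_j=T_j/2\pi i$ for $j\in J$, and $Z=(x,y)$. Write
$$H(Z)=P(x)+\sum_{I\cup J}y_js_j(x)=\tfrac12Z\cdot BZ+c\cdot Z+c' .$$
The symmetric rational matrix $B$ is one of finitely many. The entries of $c$ and $c'$ are lattice numbers which vary along the sequence.

Let $\hat s$ be the vector with entries $\lim s_i$ in the places $I$ and zero elsewhere. The $I$-components $Z_I$ converge, and
$$BZ+c\to\hat s,\qquad S=2\pi iH(Z)+\sum_I\big(\Psi(s_i)-s_i\Psi'(s_i)\big)+o(1).$$

Let $\mathcal W=\{Z:Z_I=0\}$. The class of $c$ modulo $B\mathcal W$ converges in a discrete set, so it is eventually constant. Thus $c=c_*-Bz$, where $c_*$ is any fixed lattice vector in this class and $z\in\mathcal W$ has lattice entries. Replacing $(Z,c)$ by $(Z-z,c_*)$ preserves $BZ+c$ and changes $H$ by a lattice number.

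So we may assume that $c$ is fixed and $c'=0$. Then $Z$ converges modulo $\mathcal W\cap\ker B$. A vector $z$ in this subspace satisfies $c\cdot z=\hat s\cdot z=0$, so translation by it does not change $H$. Hence $S$ converges to
$$S_*=2\pi iH(Z)+\sum_I\big(\Psi(s_i)-s_i\Psi'(s_i)\big),\tag{4.1}$$
evaluated at an exact solution of
$$BZ+c=\hat s,\qquad2\pi iZ_i=\Psi'(s_i)\quad(i\in I).\tag{4.2}$$

### 4.3. Proof of the proposition

Put $z_i=e^{2\pi is_i}$, so that $2\pi iy_i=\log(1-z_i)$. By our choice of branches, $\operatorname{Re}s_i$ and $\operatorname{Re}y_i$ are bounded. The real part of (4.2) then shows that $c$ lies in finitely many classes modulo $B\mathcal W$. We fix one representative of each.

For given $c$, the first equation of (4.2) says that $(s_i,y_i)_{i\in I}$ lies in an affine subspace $\mathcal A$ defined over $\mathbb Q$. The set
$$\mathcal V=\{z:(z,1-z)\in\exp(2\pi i\mathcal A)\}$$
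is a variety over $\bar{\mathbb Q}$. Along a smooth path in $\mathcal V$, a solution remains a solution when the logarithms are continued. By (4.1) and (4.2), $dS_*=0$ along the path.

Cut $\mathcal V$ into finitely many connected semialgebraic sets on which our branches are continuous. We see that $S_*$ takes finitely many values. Since algebraic points are dense in $\mathcal V$, each value is attained at an algebraic point.

Finally, (4.2) and the symmetry of $B$ give
$$\sum s_i\wedge y_i=1\wedge(c\cdot Z),\qquad-2\pi iS_*=\sum\Big(\mathrm{Li}_2(z_i)+\tfrac12\log z_i\log(1-z_i)\Big)+2\pi^2\,c\cdot Z.$$
So $-2\pi iS_*$ is a regulator value, with $w=2\pi i\,c\cdot Z$. ∎

## 5. Analytic continuation

The field $v_0=\overline{\nabla S}/\|\nabla S\|^2$ satisfies $dS(v_0)=1$. By Proposition 4.1, it has length $\le1/\varepsilon(\delta)$ where $\operatorname{dist}(-S,\Sigma)\ge\delta$.

### 5.1. Proof of Theorem 2.1 a)

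Let $\mathsf k(v)=e^{r_0v}/(1-e^{mv})$, whose poles form $\mathbb L$. For $|p|<N$ and $\operatorname{Re}v<-C\log N$ put
$$\Theta(v,p)=\int_{\Gamma_N}\hat A_N(x,p)\,\mathsf k(v+S)\,\varpi_N .$$
By Proposition 3.2, $G$ converges in a left half-plane. Cut the Laplace integral of Lemma 3.1 at $p=N/2$ and sum over $r$. This gives
$$G(u)=\partial_u^{\alpha_N+1}\int_{u-N/2}^u\Theta(v,u-v)\,dv+\big(\text{holomorphic in }\operatorname{Re}u<N/4\big).\tag{5.1}$$

Fix a smooth path in $\mathbb C\setminus\Sigma$ that starts in the half-plane of convergence. Prolong it backwards within this half-plane until $\operatorname{Re}u<-C\log N$. We get a path $u(\tau)$ of length $O(\log N)$, at distance $\ge2\delta$ from $\Sigma$, with $\delta$ independent of $N$.

Let $\chi$ be a cutoff function on $\mathbb C/\mathbb L$, equal to $1$ near $0$ and supported within distance $\delta$ of $0$. Move $\Gamma_N$ by the time-dependent field
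$$-u'(\tau)\,\chi(S+u(\tau))\,v_0 .$$
Each point travels a distance $O(\log N)$. So for large $N$ it stays in $\mathcal X_N$, and the flow exists for the whole time. Only a compact part of $\Gamma_N$ moves.

Along a trajectory, $e=S+u$ satisfies $e'=u'(1-\chi(e))$, so $e$ never reaches $\mathbb L$. By Stokes' theorem, integration over the moving cycle continues $\Theta(v,p)$ along the path, for all $|p|<N$.

In (5.1), integrate from $u-N/2$ straight to the start of the path, and then along the path to $u$. On this contour $|u-v|<N$ if $N$ is large. This continues $G$. ∎

### 5.2. Relative cycles

Let $u\notin\Sigma$. A *cycle over $u$* is a compact $C^1$ chain $\Delta$ of middle dimension in $\mathcal X_N$, with complex coefficients. It carries a continuous lift, still denoted $S$, of $S\bmod\mathbb L$. We require $|u+S|<N$ on $\Delta$ and $S=-u$ on $\partial\Delta$. Put
$$\Phi_N(u)=\int_\Delta\hat A_N(x,u+S)\,\varpi_N .$$

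When $u$ moves, we move $\partial\Delta$ with any field $v$ satisfying $dS(v)=1$, and add the swept chain to $\Delta$. By Stokes' theorem, any continuous family of such cycles gives the analytic continuation of $\Phi_N$.

**Lemma 5.1.** *For large $N$ there is a cycle over a point near $-u_1$, on which $|x|=O(\log N)$ and $|S|\le2|u_1|$, such that $\varphi=\partial_u^{\alpha_N+1}\Phi_N$.*

*Proof.* Let $\Gamma'$ be the cycle obtained in 5.1 at the point $u_1$. Its image under $S$ in $\mathbb C/\mathbb L$ misses a neighborhood of $-u_1$.

Take a smooth homotopy of the identity of $\mathbb C/\mathbb L$, supported in a thin annulus around $|S|=|u_1|$ and preserving $|S|$. Choose it so that it pushes the points of $S(\Gamma')$ close to this circle onto the ray through $u_1$, without crossing the opposite ray. Lift it by means of $v_0$, and call the resulting cycle $\Gamma''$.

Near the circle, $\Theta(v,p)$ is now the integral over $\Gamma''$, as long as $v$ is off the ray through $-u_1$. Let $u$ lie on that ray, with $|u|$ a regular value of $|S|$ on $\Gamma''$. The two continuations of the integral in (5.1) differ by
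$$\int_{\Gamma''}\varpi_N\oint_{|v|=|u|}\hat A_N(x,u-v)\,\mathsf k(v+S)\,dv .$$
Fubini's theorem applies here because $\log\big||S|-|u|\big|$ is locally integrable on $\Gamma''$.

By the residue theorem this equals $\Phi_N(u)$. The cycle $\Delta$ is the part of $\Gamma''$ where $|S|\le|u|$ modulo $\mathbb L$, weighted by $2\pi i$ times the residues of $\mathsf k$. The identity holds on an interval of values of $u$, hence for the germs. ∎

## 6. Growth

To reach a point $u$ we need $N$ of order $|u|$. A bound for the derivative of the field would therefore give only $e^{C|u|^2}$. We will construct a field whose rate of volume expansion does not depend on the dimension.

### 6.1. Tame fields

Choose smooth functions $\langle w\rangle>0$ and $\psi(w)$ on $\mathbb C$, equal to $|w|$ and $1/w$ for $|w|\ge\frac12$. Give $\mathcal X_N$ the metric
$$g=|dx|^2+\sum_\nu\langle w_\nu\rangle|\theta_\nu|^2,\qquad\theta_\nu=dt_\nu-\psi(w_\nu)\,dw_\nu .$$

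Call a field $v$ *tame* if three quantities are bounded independently of $N$: the length $|v|$, the sum $\sum|\theta_\nu(v)|$, and the trace norm of $\mathcal L_{e^{i\theta}v}\,g$ for all $\theta$. The flow of $e^{i\theta}v$ for time $T$ then multiplies volumes of every dimension by at most $e^{CT}$. Tameness is preserved under multiplication by a bounded function with bounded gradient.

**Lemma 6.1.** *Let $c>0$ and let $N$ be large. On $\{|\operatorname{Re}S|\ge cN\}$ there is a tame $C^1$ field $v$ with $dS(v)=1$ and $|dx(v)|\le2/\varepsilon(1)$.*

*Proof.* Using a partition of unity, we may restrict $x$ to a unit ball. Call $\nu$ *far* if $|w_\nu|\ge\frac12$ on the ball, and *near* otherwise. Boundedly many indices are near. Let $z$ consist of $x$ and the near $t_\nu$. Below, sums run over the far indices. There are $O(N)$ of them, $|w_\nu|=O(N)$, and $\sum|w_\nu|^{-3/2}\le C$.

For far $\nu$ put $\tau_\nu=t_\nu-\log(w_\nu/\lambda_\nu)$, and let $\kappa(\tau)=e^\tau-1-\tau$. Then
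$$S=S_0(z)-E,\qquad E=\sum\epsilon_\nu w_\nu\kappa(\tau_\nu),\qquad g=g_0(z)+\sum|w_\nu||d\tau_\nu|^2 .$$
The metric $g_0$ is uniformly equivalent to the Euclidean one and has bounded derivatives. If $d\tau_\nu(v)=\phi_\nu$, then
$$\mathcal L_v\big(|w_\nu||d\tau_\nu|^2\big)=|w_\nu|\operatorname{Re}\Big(\frac{dw_\nu(v)}{w_\nu}|d\tau_\nu|^2+2\,d\phi_\nu\,d\bar\tau_\nu\Big).\tag{6.1}$$
After summation, the terms containing $dz$ have bounded rank and norm $O\big((\sum|w_\nu||\nabla_z\phi_\nu|^2)^{1/2}\big)$. We call them the mixed terms.

Put
$$h_\nu=\frac{|\kappa'(\tau_\nu)|^3}{1+|\kappa'(\tau_\nu)|^3},\qquad P=\sum h_\nu.$$
Then $|dP|^2\le CP$. Let $\delta>0$ be a small constant. We construct $v$ in three regions.

*Region 1: $P\ge\delta$.* Keep $z$ fixed and take
$$\phi_\nu=-\frac{\epsilon_\nu}{Pw_\nu}\cdot\frac{h_\nu}{\kappa'(\tau_\nu)} .$$
Then $dS(v)=1$. The function $h_\nu/\kappa'$ is $C^1$ and $O(h_\nu^{2/3})$, and its derivative is $O(h_\nu^{1/3})$. By Hölder's inequality,
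$$\sum h_\nu^{1/3}/|w_\nu|\le P^{1/3}\Big(\sum|w_\nu|^{-3/2}\Big)^{2/3}\le CP^{1/3}.$$
This bounds $\sum|\phi_\nu|$ and the diagonal terms in (6.1). The length $|v|$ and the mixed terms are $O(P^{-1/2})$. The terms containing $dP$ have bounded rank and norm $O(|v||dP|/P)$. So $v$ is tame.

In the other two regions $P\le2\delta$. We choose the logarithms so that all $\tau_\nu$ are small. Then $\sum|\tau_\nu|^3\le C\delta$ and $|dE|\le CN$.

*Region 2: $P\le2\delta$ and $|E|\ge cN/4$.* Keep $z$ fixed and take $\phi_\nu=\kappa(\tau_\nu)/(N\kappa'(\tau_\nu))$. This field is tame, because there are $O(N)$ indices and $\sum|w_\nu|=O(N^2)$. Multiplying it by $-N/E$ gives the required field.

*Region 3: $P\le2\delta$ and $|E|\le cN/2$.* Here $|\operatorname{Re}S_0|\ge cN/2$, so $\operatorname{dist}(-S_0,\Sigma)\ge1$. Proposition 4.1, applied at the point $(z,\tau=0)$, gives $\|\nabla S_0\|\ge\varepsilon(1)$.

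The Hessian of $S_0$ is $O(1+\|\nabla S_0\|)$. Indeed, for near $\nu$ we have $\lambda_\nu e^{t_\nu}=w_\nu-\epsilon_\nu\partial S_0/\partial t_\nu$. The second derivative with respect to $\sigma=L_i(x)$ is $-\pi\tan\pi\sigma$ with its near poles removed, and this is bounded.

Hence $v_1=\overline{\nabla S_0}/\|\nabla S_0\|^2$ is a field in $z$ with bounded $C^1$ norm. Extend it by
$$\phi_\nu=-\frac{\tau_\nu}2\,\frac{dw_\nu(v_1)}{w_\nu}.$$
With this choice the diagonal terms in (6.1) cancel. By Hölder's inequality $\sum|\tau_\nu|/|w_\nu|\le C$. This bounds the length, the mixed terms and $\sum|\phi_\nu|$, so $v_1$ is tame. Moreover
$$dE(v_1)=\sum\epsilon_\nu\,dw_\nu(v_1)\big(\kappa(\tau_\nu)-\tfrac12\tau_\nu\kappa'(\tau_\nu)\big)=O\Big(\sum|\tau_\nu|^3\Big).$$
This function has bounded gradient, and its modulus is at most $\frac12$ if $\delta$ is small. Take $v=v_1/(1-dE(v_1))$.

Finally, patch the three fields with cutoff functions of $P$ and $E/N$. Only the third field moves $x$. ∎

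### 6.2. Passing from $N$ to $2N$

Let $\|\Delta\|$ be the volume of $\Delta$ plus that of $\partial\Delta$, in the metric $g$ and weighted by the absolute values of the coefficients. Fix a small constant $c_1>0$.

**Lemma 6.2.** *Let $\Delta\subset\mathcal X_N$ be a cycle over $u$, with $|u|=c_1N$. Suppose that $|S|<|u|$ off $\partial\Delta$, that $\Delta$ ends in a collar swept along the ray through $u$, and that $|dS|\le e^{CN}$ on $\Delta$. Then there is a cycle $\Delta'\subset\mathcal X_{2N}$ over $u$ such that*
$$\partial_u^{nN}\Phi_{2N}=\Phi_N,\qquad\|\Delta'\|\le e^{C'N}\|\Delta\|.$$
*It projects into $\Delta$, its new coordinates $\tau_\nu$ are bounded, and $|S|<|u|$ off $\partial\Delta'$.*

*Proof.* There are $2k$ new variables, where $k=nN$, and they have $|w_\nu|\ge3N/4$. Introduce coordinates $\zeta_\nu$ near $\tau_\nu=0$ by $\zeta_\nu^2=\epsilon_\nu w_\nu\kappa(\tau_\nu)$. For small $c_1$ they are defined on $|\zeta|^2\le3c_1N$, and they give a uniformly Lipschitz map from that part of $\mathcal X_N\times\mathbb C^{2k}$ to $\mathcal X_{2N}$. The new action is $S-\zeta\cdot\zeta$, and $\varpi_{2N}=\varpi_N\wedge J(x,\zeta)\,d\zeta$ for a holomorphic $J$.

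Let $\mathbb B\subset\mathbb R^{2k}$ be the unit ball. Define $\Delta'$ by letting $\zeta$ run over $\sqrt{u+S}\;\mathbb B$ above each point of $\Delta$. After a reparametrization of the collar this is a $C^1$ chain. The new action on it is a convex combination of $S$ and $-u$, and equals $-u$ on the boundary.

The Gaussian expansion of (3.1) at $\zeta=0$ is Stirling's series. So, for a suitable orientation, we have the identity of formal series in $1/r$
$$A_N(x,r)=r^kA_{2N}(x,r)\int_{\mathbb R^{2k}} e^{-r\zeta\cdot\zeta}J(x,\zeta)\,d\zeta.$$
Its Borel transform says that
$$\int_{\sqrt p\,\mathbb B}\hat A_{2N}(x,p-\zeta\cdot\zeta)\,J\,d\zeta$$
is the $k$-fold primitive of $\hat A_N(x,p)$ vanishing to order $k$ at $p=0$. Put $p=u+S$, integrate over $\Delta$, and differentiate $k$ times. No boundary terms appear, and we get $\partial_u^k\Phi_{2N}=\Phi_N$.

A ball or sphere of radius $\sqrt{2|u|}$ in $\mathbb R^{2k}$ has volume $\le C^N$. The variation of the factor $\sqrt{u+S}$ is a perturbation of real rank $\le2$. It multiplies the Jacobian by at most $(1+|dS|\,|u+S|^{-1/2})^2$. The negative power of $|u+S|$ is absorbed by the power of the radius. This proves the bound. ∎

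### 6.3. Proof of Theorem 2.1 b)

Enlarge the sector slightly, and let $\theta$ range over its directions. Take $c_1$ small, with $c_1\le c_0\varepsilon(1)/8$.

For $N=2^jN_0$ we construct cycles $\Delta_N\subset\mathcal X_N$ over $c_1Ne^{i\theta}$, depending continuously on $\theta$. They will represent the given branch as $\varphi=\partial^{\alpha_N+1}\Phi_N$. On them we require $|x|\le c_0N/2$ and
$$|t_\nu|\le CN,\qquad\sum_\nu\Big|\operatorname{Re}t_\nu-\log\frac{\langle w_\nu\rangle}{\lambda_\nu}\Big|\le CN.\tag{6.2}$$
Since $\sum_\nu|\log(\langle w_\nu\rangle/\lambda_\nu)|=O(N)$, the bounds (6.2) imply
$$|dS|\le e^{C'N},\qquad|\varpi_N|\le e^{C'N}.\tag{6.3}$$

To obtain $\Delta_{N_0}$, take the cycle of Lemma 5.1. Move it with $v_0$ along a fixed path into the sector, and then along the ray. Then $|x|\le O(\log N_0)+c_1N_0/\varepsilon(1)$, which is at most $c_0N_0/2$ for large $N_0$.

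Given $\Delta_N$, apply Lemma 6.2. Then move $u$ along the ray up to $|u|=4c_1N$, using the field of Lemma 6.1 on $\mathcal X_{2N}$. By the choice of $c_1$, the point $x$ stays in $B_{2N}$, and $|x|\le c_0N$ while $|u|\le2c_1N$. Let $\Delta_{2N}$ be the cycle reached at $|u|=2c_1N$.

By tameness and Lemma 6.2, this step adds $O(N)$ to the left sides of (6.2). Summing the geometric series shows that (6.2), and hence (6.3), holds at all stages with one constant. Each step then multiplies $\|\Delta\|$ by at most $e^{CN}$. Summing again, $\|\Delta\|\le e^{CN}$ at all stages.

With Lemma 3.1 we obtain
$$|\Phi_{2N}(u)|\le e^{CN}\qquad\text{for }c_1N\le|u|\le4c_1N$$
in the enlarged sector. If $\frac32c_1N\le|u|\le3c_1N$ and $u$ lies in the original sector, this region contains a disk of radius $c_2N$ about $u$, with $c_2>0$ fixed. Since $\alpha=\alpha_{2N}+1=O(N)$, Cauchy's estimate gives
$$|\varphi(u)|\le\frac{\alpha!}{(c_2N)^\alpha}\,e^{CN}\le e^{C''|u|}.$$
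These annuli cover all large $|u|$. This completes the proof of Theorem 2.1, and with it the proofs of Theorems 0.1 and 0.2. ∎
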